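\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\purec}{\textnormal{\textsc{Pure-Circuit}}}
\newcommand{\NOT}{\textnormal{\textsf{NOT}}}
\newcommand{\NOR}{\textnormal{\textsf{NOR}}}
\newcommand{\PURIFY}{\textnormal{\textsf{PURIFY}}}
\newcommand{\NPURIFY}{\textnormal{\textsf{NPURIFY}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\by}{\mathbf{y}}

\title{Tight Inapproximability of Fisher Market Equilibria\\ with Piecewise-Linear Concave Utilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the goods of a Fisher market can be cleared in polynomial time when every buyer must receive an optimal bundle. For piecewise-linear concave utilities, we prove that keeping each demand within a factor $1\pm\eps$ of the supply is $\PPAD$-hard for every constant $\eps<1$. This is tight, because $\eps=1$ is trivial. The best earlier bound was $\eps<1/9$, which Deligkas, Fearnley, Hollender, and Melissourgos [2026] proved for separable utilities. For that subclass we raise the bound to $1/3$ in Fisher markets and to $2/3$ in exchange markets.
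\end{abstract}

\section{Introduction}

A Fisher market consists of divisible goods and of buyers who come with budgets and concave utility functions. At equilibrium prices, each buyer takes a best affordable bundle and the demand for each good meets its supply. The model is a basic one in economics and fair division, and its equilibria exist under mild conditions.

For computational purposes, general concave utilities are represented by piecewise-linear concave (PLC) functions. Finding an equilibrium is then $\PPAD$-hard, even if utilities are separable across goods (SPLC)~\cite{CT09,VY11}. The usual relaxation keeps the bundles optimal and lets the demand for a good be anywhere between $1-\eps$ and $1+\eps$ times its supply. At $\eps=1$ the problem is trivial, since sufficiently high prices push every demand below the supply. The question is whether any constant $\eps<1$ can be achieved efficiently.

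Deligkas, Fearnley, Hollender, and Melissourgos proved hardness for $\eps<1/11$~\cite{DFHM24fisher} and later for $\eps<1/9$~\cite{DFHM26}. Their markets are SPLC. To our knowledge, nothing stronger was known for general PLC utilities, and the whole range from $1/9$ to $1$ was open.

\paragraph{Our Contribution.} We close this gap for PLC utilities. No nontrivial constant can be achieved in polynomial time unless $\PPAD=\mathsf{FP}$.

\begin{theorem}\label{thm:main}
For every constant $\eps<1$, it is $\PPAD$-hard to compute an $\eps$-approximate equilibrium of a Fisher market with PLC utilities in which each buyer values at most four goods. For every constant $k\ge1$, the problem stays hard if each demand is only required to lie between $m^{-k}$ and $m^{k}$ times the supply, where $m$ is the number of goods.
\end{theorem}

Replacing one gadget in the reduction improves the known bounds for separable utilities as well.

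\begin{theorem}\label{thm:splc}
With SPLC utilities, computing an $\eps$-approximate equilibrium is $\PPAD$-complete in Fisher markets for every constant $\eps<1/3$, and in exchange markets for every constant $\eps<2/3$. Both bounds hold for capped-linear utilities with at most three valued goods per buyer.
\end{theorem}

We do not know whether these two constants are tight. We do show that $1/3$ is a structural threshold for SPLC Fisher markets. Below it, a bounded change of budgets can force an arbitrarily large change of prices, and our reduction relies on this. Above it, this cannot happen.

\begin{theorem}\label{thm:barrier}
Let $1/3<\eps<1$. Take an SPLC Fisher market with unit supplies in which every good has a buyer who is insatiable in it. For any two budget vectors $B$ and $B'$, there are $\eps$-approximate equilibrium prices $p$ for $B$ and $p'$ for $B'$ with
\[
\|p-p'\|_1\le \frac{\|B-B'\|_1}{3\eps-1}.
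\]
For $\eps<1/3$, the statement is false with any constant in place of $1/(3\eps-1)$.
\end{theorem}

Section~\ref{sec:prelim} contains the definitions, and Sections~\ref{sec:main} to~\ref{sec:barrier} contain the three proofs. In Appendix~\ref{sec:weak} we use the PCP-for-$\PPAD$ conjecture to extend both hardness results for Fisher markets to approximately optimal bundles.

\subsection{Technical Overview}

We start from a device that Chen and Li~\cite{CL25} introduced for pacing equilibria in second-price auctions. They attach to each variable a rich auxiliary buyer who creates a tie when the variable reaches a prescribed floor. Above the floor this buyer has no effect. At the floor, the tie lets it absorb whatever the others do not take. A negation gate then comes from a budget that must first pay for the input, and such gates suffice to encode the $\purec$ problem of~\cite{DFHM24}.

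We apply this device to prices. Each good that carries a signal gets an \emph{anchor}, a buyer whose budget is large compared with the floor and who ties on the good there. If the other buyers want less than $1-\eps$ units, the anchor must buy some, so the price is at the floor. Negation is done by an \emph{inverter}, a buyer who purchases $c$ units of an input good and spends what remains on an output good. Buyers of this kind also appear in~\cite{DFHM24fisher}.

Markets pose a difficulty that auctions do not. In a second-price auction, a losing bid sets a payment at no cost to the bidder who placed it. In a market, a buyer reads a price by buying the good, which adds to its demand. We therefore need $c<1-\eps$, and an input price of $H$ moves only $cH$ money. As $\eps$ grows, signals fade at every gate. We accept this loss in the gates and follow each of them with an \emph{amplifier}.

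With separable utilities, the amplifier is a long chain of inverters whose budgets grow geometrically. The next inverter in the chain already holds $c$ units of the output good, so an injection of $cH$ money forces a price of about $cH/(1+\eps-c)$. For $c$ close to $1-\eps$, this exceeds $H$ precisely when $\eps<1/3$. In an exchange market the owner of a good also responds to its price, and this raises the limit to $2/3$.

To reach every $\eps<1$, we build a concave buyer who behaves almost like a discrete one. This \emph{switch} buys a bundle $a$ if it can afford it, and turns to an unrelated bundle $b$ once $a$ is slightly too expensive. A concave buyer would normally just buy slightly less of $a$. We prevent this by padding $b$ with many different amounts of a third good, so that one padded version always costs almost the entire budget, and by making the cheaper versions much worse. We use two switches. A rich one pins the price of a reference good to $1$ with high precision, however loosely the market clears. The first choice of the other consists of a large amount of the reference good and a little of the input. A small rise in the input price then redirects its large budget to the output.

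\subsection{Additional Related Works}

\paragraph{Algorithms for Markets.} Fisher equilibria with homogeneous utilities solve a convex program~\cite{Eis61}, and the linear case has combinatorial algorithms~\cite{DPSV08}. For PLC utilities, there is an exact polynomial-time algorithm when the number of goods is fixed~\cite{DK08}, and an approximation scheme when the number of buyers is fixed~\cite{GTV22}. The latter also relaxes the optimality of bundles.

\paragraph{Hardness of Equilibria.} SPLC exchange markets were shown hard at inverse-polynomial accuracy in~\cite{CDDT09}, at a small constant accuracy in~\cite{Rub18}, and for $\eps<1/11$ in~\cite{DFHM24fisher}. For pacing equilibria, Chen and Li~\cite{CL25} proved hardness for every error below $1/3$, and Liu~\cite{Liu26} made the bound tight. Their error measures unspent budget, and all goods clear exactly. Buyers who pick the best affordable bundle from a list are natural for indivisible goods, and they drive the hardness of course allocation~\cite{OPR16}. Our switch reproduces that behavior with a concave utility over divisible goods.

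\section{Preliminaries}\label{sec:prelim}

\subsection{Fisher and Exchange Markets}

A Fisher market has $m$ goods with supplies $s_j>0$. Buyer $i$ has a budget $B_i>0$ and a utility $u_i:\mathbb{R}^m_{\ge0}\to\mathbb{R}_{\ge0}$ with $u_i(0)=0$. A change of units makes all supplies equal to one, but other values will be convenient.

A utility is \emph{PLC} if it is the minimum of an explicit list of affine functions with nonnegative rational coefficients. It is \emph{SPLC} if it is given as $\sum_j u_{ij}(x_j)$, where each $u_{ij}$ is a PLC function of one variable. It is \emph{capped-linear} if, moreover, each $u_{ij}(y)$ has the form $vy$ or $v\min(y,c)$.

A buyer \emph{values} good $j$ if its utility depends on $x_j$, and it is \emph{insatiable} in $j$ if its utility is strictly increasing in $x_j$. We always require each buyer to be insatiable in some good. Exact equilibria exist in such markets (see, e.g.,~\cite{GTV22}).

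\begin{definition}[Approximate Equilibria]\label{def:eq}
Let $0\le\ell\le1\le h$. Prices $p\ge0$ and bundles $x_i\ge0$ form an \emph{$[\ell,h]$-equilibrium} if
\begin{itemize}
\item[(a)] Bundles are optimal: each $x_i$ maximizes $u_i$ subject to $p\cdot x_i\le B_i$.
\item[(b)] Goods approximately clear: $\ell s_j\le\sum_i x_{ij}\le h s_j$ for each good $j$.
\end{itemize}
An \emph{$\eps$-approximate equilibrium} is a $[1-\eps,1+\eps]$-equilibrium.
\end{definition}

We use three consequences of (a) throughout. A good in which some buyer is insatiable has a positive price. Every buyer spends its whole budget. No buyer pays for a quantity that it could discard without losing utility.

In an \emph{exchange market}, buyer $i$ owns a bundle $w_i$, its budget is $p\cdot w_i$, and the supply is $\sum_i w_i$. Definition~\ref{def:eq} is otherwise unchanged. Draw an edge from $i$ to $i'$ if $i$ owns part of a good in which $i'$ is insatiable. As usual, we require this graph to be strongly connected. Under our requirements, finding an exact equilibrium of an SPLC Fisher or exchange market is in $\PPAD$~\cite{VY11}, so only hardness needs a proof in Theorem~\ref{thm:splc}.

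\subsection{The \purec{} Problem}

An instance consists of nodes $[n]$ and gates on distinct nodes, with each node the output of exactly one gate. A solution is a map $\by:[n]\to\{0,1,\bot\}$ that obeys every gate:
\begin{itemize}
\item \NOT{} has input $u$ and output $v$. If $\by[u]\in\{0,1\}$, then $\by[v]=1-\by[u]$.
\item \NOR{} has inputs $u,v$ and output $w$. If both inputs are $0$, then $\by[w]=1$. If some input is $1$, then $\by[w]=0$.
\item \NPURIFY{} has input $u$ and outputs $v,w$. At least one output lies in $\{0,1\}$. If $\by[u]\in\{0,1\}$, then both outputs equal $1-\by[u]$.
\end{itemize}
The out-degree of a node is the total number of outputs of the gates that read it.

\begin{theorem}[\cite{DFHM24}]\label{thm:pc}
\purec{} is $\PPAD$-complete, even if all out-degrees are at most two.
\end{theorem}

The original statement uses \PURIFY, which is \NPURIFY{} followed by a \NOT{} on each output. We take the present gate set from~\cite{CL25}.

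\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Given a \purec{} instance and an integer $K\ge2$, we build a market with $m=6n$ goods in time $\mathrm{poly}(n,K)$. Each of its $[1/K,K]$-equilibria will encode a solution. The two claims of Theorem~\ref{thm:main} follow by taking $K\ge1/(1-\eps)$ and $K=\lceil m^k\rceil$, respectively.

Most of the construction is reused in Section~\ref{sec:splc}. We therefore describe it for parameters $0<\ell<1<h$ and $0<\kappa\le1/(2h)$, and we put
\[
G=4(2h+1)/\ell .
\]
In this section $\ell=1/K$, $h=K$ and $\kappa=1/(4K)$. We write $p(e)$ for the price of a good $e$, and $x(e)$ for its quantity in a bundle $x$.

\paragraph{Anchors.} Certain goods are called \emph{signal goods}, and they have supply one. For each signal good $e$ we add a good $z_e$ of supply one and a buyer, the \emph{anchor} of $e$. The anchor has budget $1$ and utility
\[
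x(z_e)+\kappa\ell\cdot x(e).
\]
No other buyer values $z_e$. Let $\phi=\kappa\ell/(2h)$.

\paragraph{Inverters.} An \emph{inverter} has a budget, a cap $c$, a set $I$ of one or two input goods, and an output good $o$. All of these goods are signal goods. Its utility is
\[
x(o)+M\sum_{e\in I}\min\big(x(e),c\big),\qquad\text{where } M=2P/\phi .
\]
Here $P$ is an upper bound on the price of a signal good in any $[\ell,h]$-equilibrium. At least $\ell$ units of each signal good are sold, so we may take $\ell P$ to be the largest total budget of the buyers who value one signal good. No budget will depend on $M$.

\paragraph{Variable encodings.} Each node $v$ gets two signal goods $f_v$ and $g_v$, an inverter $b_v$ with cap $\ell/4$ and output $f_v$, and an amplifier from $f_v$ to $g_v$. We decode prices by
\begin{equation}\label{eq:decode}
\by[v]=\begin{cases}
0&\text{if }p(g_v)\le1,\\
1&\text{if }p(g_v)\ge G,\\
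\bot&\text{otherwise.}
\end{cases}
\end{equation}
The inputs and the budget of $b_v$ depend on the gate whose output is $v$.

\paragraph{\NOT{} gates.} For input $u$ and output $v$, the inverter $b_v$ has input $g_u$ and budget $h+1$.

\paragraph{\NOR{} gates.} For inputs $u,v$ and output $w$, the inverter $b_w$ has inputs $g_u,g_v$ and budget $h+1$.

\paragraph{\NPURIFY{} gates.} For input $u$ and outputs $v,w$, both $b_v$ and $b_w$ have input $g_u$. Their budgets are $h+1$ and $2h+1$, respectively.

\paragraph{Switches.} The amplifiers use a new kind of buyer. Let
\[
D=16KG,\qquad \sigma=\frac1{8KD},\qquad \rho=\sigma^2,\qquad N=\frac{2K^2}{\rho}+1 .
\]
A \emph{switch} has a budget $B$, a padding good $Y$, and two bundles that contain none of $Y$: a first choice $a\ne0$ and a fallback $b$. With $\Delta=\rho B/(2K)$, its \emph{packages} are as follows.
\begin{itemize}
\item The bundle $a$ is a package of worth $1$.
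\item For $1\le t\le N$, package $t$ consists of $b$ and $t\Delta$ units of $Y$. Its worth is $1-\rho^t$.
\item Package $0$ is empty. Its worth is $1-\rho^0=0$.
\end{itemize}
Let $W(x)$ be the largest expected worth of a probability distribution over packages whose expected bundle is at most $x$ in every coordinate. The utility of the switch is
\[
W(x)+\frac{\rho^{N+1}}{KB}\cdot x(Y).
\]
This function is concave, nondecreasing and piecewise linear, it vanishes at $0$, and it is strictly increasing in $x(Y)$. Our switches value at most four goods. Thus $W$ is described by the convex hull of $N+2$ points and a constant number of rays in dimension at most five, and its affine pieces can be listed in time $\mathrm{poly}(K)$.

\paragraph{Amplifiers.} An amplifier from $f$ to $g$ has two goods of its own. The reference good $R$ has supply $S=2KD$, and the padding good $Y$ has supply $S'=D+2KS$. It also has three buyers.
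\begin{enumerate}
\item A buyer with budget $S'$ and utility $x(Y)$.
\item The \emph{pinning switch}, with budget $2KS$. Its first choice is $2KS$ units of $R$, and its fallback is empty.
\item The \emph{driving switch}, with budget $D$. Its first choice is $1/(2K)$ units of $f$ together with $D-1/(4K)$ units of $R$. Its fallback is $4K$ units of $g$.
\end{enumerate}
Both switches use $Y$ for padding.

\subsection{Proof of Correctness}

The market has six goods per node, and each buyer values at most four goods. Fix an $[\ell,h]$-equilibrium. We first determine what the three kinds of buyers do.

\begin{lemma}[Anchors]\label{lem:anchor}
Every signal good $e$ has $p(e)\ge\phi$. If the buyers other than its anchor demand less than $\ell$ units of $e$ in total, then $p(e)\le\kappa$.
\end{lemma}
\begin{proof}
Both $e$ and $z_e$ have positive prices. Only the anchor buys $z_e$, so it buys between $\ell$ and $h$ units, and $p(z_e)\le1/\ell$. Since it buys $z_e$, optimality gives $p(e)\ge\kappa\ell\,p(z_e)$.

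If the anchor also buys $e$, the two goods tie and $p(e)=\kappa\ell\,p(z_e)\le\kappa$. This proves the second claim. It also shows that the anchor spends at most $h\kappa\le1/2$ on $e$. Hence it spends at least $1/2$ on $z_e$, so $p(z_e)\ge1/(2h)$ and $p(e)\ge\phi$.
\end{proof}

\begin{lemma}[Inverters]\label{lem:inv}
Consider an inverter with budget $B$, cap $c$ and inputs $I$, and let $C=c\sum_{e\in I}p(e)$. It buys at most $c$ units of each input. It spends $\min(B,C)$ on its inputs and $\max(B-C,0)$ on its output.
\end{lemma}
\begin{proof}
Units beyond the cap have no value. Up to the cap, an input yields at least $M/P=2/\phi$ utility per unit of money. By Lemma~\ref{lem:anchor}, the output yields at most $1/\phi$. So the inverter fills its caps before it buys any of the output.
\end{proof}

\begin{lemma}[Switches]\label{lem:switch}
Suppose that $1/K\le p(Y)\le2K$, and let $x$ be an optimal bundle of a switch. There are $\alpha,\beta\ge0$ with $\alpha+\beta\le1$ and $x\ge\alpha a+\beta b$, with equality on every positively priced good other than $Y$, such that:
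\begin{itemize}
\item[(i)] if $p\cdot a\le B$, then $\alpha\ge1-\sigma$;
\item[(ii)] if $p\cdot a\ge(1+\sigma)B$ and $p\cdot b\le B/2$, then $\alpha\le3\sigma$ and $\beta\ge1/2$.
\end{itemize}
\end{lemma}
\begin{proof}
Take a distribution that attains $W(x)$. Let $\alpha$ be the probability of $a$, and let $\beta$ be the total probability of packages $1,\dots,N$. Then $x\ge\alpha a+\beta b$. Any excess in a good other than $Y$ could be discarded, which gives the claimed equality. Since $x(Y)\le KB$, the utility of $x$ is at most $W(x)+\rho^{N+1}$.

In case (i), the switch can secure utility $1$ by buying $a$. Every other package is worth at most $1-\rho^N$. Hence $1\le1-(1-\alpha)\rho^N+\rho^{N+1}$, and $1-\alpha\le\rho\le\sigma$.

In case (ii), one step of padding costs $\Delta\,p(Y)\le\rho B$, so package $1$ is affordable. Package $N$ costs at least $N\Delta/K>B$. Let $t$ be the largest index of an affordable package. Then $1\le t<N$, and package $t$ costs more than $(1-\rho)B$. Let $\mu$ be the total probability of packages $0,\dots,t-1$. Comparing $x$ with package $t$ gives
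\[
1-\rho^t\le1-\mu\rho^{t-1}+\rho^{N+1},
\]
so $\mu\le2\rho$.

The expected cost of the distribution is at most $B$. The bundle $a$ exceeds the budget by at least $\sigma B$, and the packages after $t$ exceed it too. Package $t$ saves at most $\rho B$, and each earlier package saves at most $B$. Therefore
\[
\alpha\sigma B\le\rho B+\mu B\le3\sigma^2B .
\]
Thus $\alpha\le3\sigma$, and $\beta\ge1-\alpha-\mu\ge1/2$.
\end{proof}

The next lemma lists everything that the gates need from an amplifier.

\begin{lemma}[Amplifiers]\label{lem:amp}
The amplifier from $f$ to $g$ has the following properties.
\begin{itemize}
\item[(A1)] Its buyers demand less than $\ell$ units of $f$.
\item[(A2)] If $p(f)\le\kappa$, its buyers demand less than $\ell/2$ units of $g$.
\item[(A3)] If $p(f)\ge1$, then $p(g)\ge2G$.
\end{itemize}
\end{lemma}
\begin{proof}
The money spent on $Y$ lies between $S'$ and $2S'$, and the quantity sold lies between $S'/K$ and $KS'$. So $1/K\le p(Y)\le2K$, and Lemma~\ref{lem:switch} applies to both switches.

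We claim that $1<p(R)<1+\sigma$. If $p(R)\le1$, the pinning switch demands at least $(1-\sigma)2KS>KS$ units of $R$, which is too many. If $p(R)\ge1+\sigma$, it demands at most $6\sigma KS<S/(2K)$ units. The driving switch demands at most $D=S/(2K)$ units, and nobody else buys $R$. The total is then below $S/K$, which is too few.

The driving switch is the only buyer of the amplifier who values $f$ or $g$, and both goods have positive prices. It takes at most $1/(2K)$ units of $f$, which proves (A1). Let $a$ and $b$ be its first choice and fallback.

If $p(f)\le\kappa$, then
\[
p\cdot a\le\frac1{8K}+\Big(D-\frac1{4K}\Big)+\sigma D=D .
\]
By Lemma~\ref{lem:switch}(i), the switch demands at most $4K\sigma=1/(2D)<1/(2K)$ units of $g$. This proves (A2).

If $p(f)\ge1$, then $p\cdot a\ge D+1/(4K)\ge(1+\sigma)D$. Suppose that $p(g)<2G$. Then $p\cdot b<8KG=D/2$. By Lemma~\ref{lem:switch}(ii), the switch demands at least $2K>h$ units of $g$, which is impossible. This proves (A3).
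\end{proof}

The remaining lemmas use only Lemmas~\ref{lem:anchor} and~\ref{lem:inv} and properties (A1)--(A3).

\begin{lemma}\label{lem:transmit}
If $b_v$ spends nothing on $f_v$, then $p(g_v)\le\kappa$, and so $\by[v]=0$. If $b_v$ spends at least $h$ on $f_v$, then $p(g_v)\ge2G$, and so $\by[v]=1$.
\end{lemma}
\begin{proof}
In the first case, (A1) and Lemma~\ref{lem:anchor} give $p(f_v)\le\kappa$. By (A2), the amplifier demands less than $\ell/2$ units of $g_v$. At most two inverters have $g_v$ as an input, and each takes at most $\ell/4$ units. Lemma~\ref{lem:anchor} now gives $p(g_v)\le\kappa$.

In the second case, $p(f_v)\ge1$ because at most $h$ units of $f_v$ are sold. The claim follows from (A3).
\end{proof}

\begin{lemma}[Correctness of \NOT{} and \NOR{} gates]\label{lem:nor}
The assignment~\eqref{eq:decode} satisfies every \NOT{} gate and every \NOR{} gate.
\end{lemma}
\begin{proof}
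The inverter of the output node has budget $h+1$. If all inputs are $0$, filling its caps costs at most $\ell/2<1$, so it spends at least $h$ on its output good. If some input is $1$, filling its caps costs at least $\ell G/4=2h+1$, so it spends nothing there. Lemma~\ref{lem:transmit} gives the required output in both cases.
\end{proof}

\begin{lemma}[Correctness of \NPURIFY{} gates]\label{lem:pur}
The assignment~\eqref{eq:decode} satisfies every \NPURIFY{} gate.
\end{lemma}
\begin{proof}
Let $u$ be the input and $v,w$ the outputs, and let $C=\ell\,p(g_u)/4$. We apply Lemmas~\ref{lem:inv} and~\ref{lem:transmit}. If $C\ge h+1$, then $b_v$ has nothing left and $\by[v]=0$. If $C<h+1$, then $b_w$ has more than $h$ left and $\by[w]=1$. So one output is always in $\{0,1\}$.

If $\by[u]=0$, then $C<1$, both inverters have more than $h$ left, and both outputs are $1$. If $\by[u]=1$, then $C\ge2h+1$, neither has anything left, and both outputs are $0$.
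\end{proof}

Thus $\by$ solves the \purec{} instance, and Theorem~\ref{thm:main} follows from Theorem~\ref{thm:pc}.

\section{Proof of Theorem~\ref{thm:splc}}\label{sec:splc}

We may assume that $\eps$ is positive and rational. Let $\ell=1-\eps$ and $h=1+\eps$. Anchors and inverters are capped-linear and value at most three goods. We keep the variable encodings and the gates, and we replace only the amplifier.

\paragraph{Parameters.} Choose rationals $0<c<\ell$ and $0\le w<1$ with
\[
2c+w>h .
\]
This is possible when $\eps<2/3$. For the Fisher case we take $w=0$, which is possible when $\eps<1/3$. By continuity there is a rational $\lambda>1$ with
\[
\xi:=c\lambda+w-(h-c)\lambda^2>0 .
\]
Set
\[
\theta=\frac{c}{2h\lambda},\qquad
\kappa=\min\Big(\frac{\theta\xi}{3},\ \frac{c\theta}{6},\ \frac1{2h}\Big),\qquad
H_0=1,\qquad H_t=\theta\lambda^t\quad(t\ge1).
\]
Fix an even $T\ge2$ with $(h-c)H_T/h\ge2G$. All of these numbers depend only on $\eps$.

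\paragraph{Amplifiers.} The amplifier from $f$ to $g$ is a chain of signal goods $e_0=f,e_1,\dots,e_T=g$. The goods $e_1,\dots,e_{T-1}$ are new and have their own anchors. For $1\le t\le T$, an inverter $d_t$ has input $e_{t-1}$, cap $c$, output $e_t$, and $cH_{t-1}-\kappa>0$ units of money. If $t\ge2$, it also owns $w$ units of $e_{t-2}$. For $w=0$ this describes a Fisher market.

\paragraph{Exchange markets.} In the exchange case, money is an additional good, and each buyer owns as many units of it as its stated amount of money or budget. We add a banker whose utility is the amount of money it consumes. The banker owns all the remaining supply of the other goods, which is a positive part of each. It therefore has edges to and from every other buyer, so the market is strongly connected.

Money has a positive price in any approximate equilibrium, and we scale this price to $1$. Every buyer then has its stated budget, except that the budget of $d_t$ for $t\ge2$ is
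\[
cH_{t-1}-\kappa+w\,p(e_{t-2}).
\]
The budgets of the buyers who value $e_t$ depend only on $p(e_{t-1})$ and $p(e_{t-2})$. Induction on $t$ thus gives a constant bound $P$ on the prices of all signal goods, independent of $M$. With this $P$, Lemmas~\ref{lem:anchor} and~\ref{lem:inv} hold as before.

\subsection{Proof of Correctness}

\begin{lemma}\label{lem:chain}
In every $[\ell,h]$-equilibrium, the chain satisfies (A1)--(A3).
\end{lemma}
\begin{proof}
Property (A1) holds because $c<\ell$. Call $e_t$ \emph{low} if $p(e_t)\le\kappa$ and \emph{high} if $p(e_t)\ge H_t$. We establish two steps. When $t=1$, the hypothesis on $e_{t-2}$ is omitted.

\emph{Suppose that $e_{t-1}$ is high and $e_{t-2}$ is low.} The budget of $d_t$ is at most $cH_{t-1}\le c\,p(e_{t-1})$, so $d_t$ buys none of $e_t$. If $t<T$, then $d_{t+1}$ takes at most $c<\ell$ units of $e_t$, and $e_t$ is low by Lemma~\ref{lem:anchor}.

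\emph{Suppose that $e_{t-1}$ is low and $e_{t-2}$ is high.} Let $L$ be the amount that $d_t$ spends on $e_t$. We claim that
\begin{equation}\label{eq:L}
L\ge(h-c)H_t+\kappa .
\end{equation}
For $t=1$, we have $L\ge c-2\kappa\ge c/2+\kappa$, while $(h-c)H_1\le c/2$. For $t\ge2$, we use $H_0\ge\theta$ to get
\[
L\ge cH_{t-1}+wH_{t-2}-2\kappa
\ge\theta\lambda^{t-2}(c\lambda+w)-2\kappa
\ge(h-c)H_t+\theta\xi-2\kappa ,
\]
and $\theta\xi\ge3\kappa$. This proves~\eqref{eq:L}.

If $t=T$, it follows that $p(g)\ge L/h\ge2G$. If $t<T$, we show that $e_t$ is high. Otherwise $p(e_t)<H_t$, and Lemma~\ref{lem:inv} shows that $d_{t+1}$ spends at least $c\,p(e_t)-\kappa$ on $e_t$. The total spending on $e_t$ is then at least
\[
(h-c)H_t+c\,p(e_t)>h\,p(e_t),
\]
so more than $h$ units are demanded, which is impossible.

By induction, if $e_0$ is low or high, then $e_0,\dots,e_{T-1}$ alternate between the two states. Recall that $T$ is even. If $p(f)\le\kappa$, the first step applies at $t=T$ and gives (A2). If $p(f)\ge1$, the second step applies at $t=T$ and gives (A3).
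\end{proof}

Lemmas~\ref{lem:transmit} to~\ref{lem:pur} now apply without change, which proves Theorem~\ref{thm:splc}.

\section{Proof of Theorem~\ref{thm:barrier}}\label{sec:barrier}

Let $1/3<\eps<1$. We choose the two equilibria together, using all the slack in clearing to pull their prices toward each other.

\begin{lemma}\label{lem:pair}
There are $\eps$-approximate equilibria $(p,x)$ for $B$ and $(p',x')$ for $B'$ with the following property. Whenever $p_j\ne p'_j$, the demand for $j$ is $1+\eps$ where its price is higher and $1-\eps$ where its price is lower.
\end{lemma}
\begin{proof}
Let $v_{\min}$ and $v_{\max}$ be the smallest and largest positive slopes of the utilities, and let $B_{\min}$ be the smallest entry of $B$ and $B'$. Choose
\[
0<\underline p<\frac{v_{\min}B_{\min}}{2m\,v_{\max}},\qquad
\overline p>\frac{\max(\|B\|_1,\|B'\|_1)}{1-\eps}.
\]
To a point $(p,p')\in[\underline p,\overline p]^{2m}$, associate the set of all excess vectors $(E,E')$ of the form
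\[
E_j=\sum_i x_{ij}-(1-\eps\tau_j),\qquad E'_j=\sum_i x'_{ij}-(1+\eps\tau_j).
\]
Here $x$ and $x'$ consist of optimal bundles for $(p,B)$ and $(p',B')$. The number $\tau_j$ is the sign of $p'_j-p_j$ if the two prices differ, and it ranges over $[-1,1]$ otherwise.

This correspondence is bounded, has a closed graph, and has nonempty convex values. Pair it with the correspondence that maps an excess vector to the points of the box maximizing the inner product with it. Kakutani's theorem gives prices and excesses such that an excess is positive only at price $\overline p$ and negative only at price $\underline p$.

At price $\overline p$ the demand is below $1-\eps$. So no excess is positive, and every demand is below $2$. Suppose that some good $j$ has price $\underline p$, and take a buyer who is insatiable in $j$. This buyer spends at least $B_{\min}$ on fewer than $2m$ units, so it buys a good whose price exceeds $B_{\min}/(2m)$. By the choice of $\underline p$, it would gain by moving a little money from that good to $j$. Hence no price equals $\underline p$, and all excesses vanish.
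\end{proof}

Fix these two equilibria. By separability and Lagrangian duality, buyer $i$ has a multiplier $\alpha_i>0$ such that each $x_{ij}$ maximizes $\alpha_iu_{ij}(y)-p_jy$ over $y\ge0$. Define $\alpha'_i$ likewise. Comparing the two maximizers shows that $x'_{ij}\le x_{ij}$ whenever $p'_j/\alpha'_i>p_j/\alpha_i$, and symmetrically.

Let $\chi_i\in\{-1,0,1\}$ be the sign of $\alpha'_i-\alpha_i$, and let $\Delta_{ij}=p'_jx'_{ij}-p_jx_{ij}$. Since budgets are fully spent,
\begin{equation}\label{eq:total}
\sum_j\sum_i\chi_i\Delta_{ij}=\sum_i\chi_i(B'_i-B_i)\le\|B-B'\|_1 .
\end{equation}

If $p'_j=p_j$, then $\chi_i\Delta_{ij}\ge0$ for every $i$. If $p'_j>p_j$, we claim that
\[
\chi_i\Delta_{ij}\ge\Delta_{ij}-2(p'_j-p_j)x_{ij}.
\]
This is immediate for $\chi_i=1$. For $\chi_i\le0$ we have $x'_{ij}\le x_{ij}$, so $\Delta_{ij}\le(p'_j-p_j)x_{ij}$, which gives the claim. Summing over $i$ and using Lemma~\ref{lem:pair},
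\[
\sum_i\chi_i\Delta_{ij}\ge(1+\eps)p'_j-(1-\eps)p_j-2(1-\eps)(p'_j-p_j)\ge(3\eps-1)(p'_j-p_j).
\]
The case $p'_j<p_j$ is symmetric. Together with~\eqref{eq:total}, this proves the bound in Theorem~\ref{thm:barrier}.

For the last claim, it suffices to treat rational $\eps\in(0,1/3)$. Take a single chain from Section~\ref{sec:splc} with $w=0$, with anchors on all its signal goods. Its length can be chosen to make $G$ as large as we like. Add a buyer with utility $x(f)$. If this buyer has budget $h$, then $p(f)\ge1$ and $p(g)\ge2G$. If its budget is less than $(\ell-c)\phi$, then Lemmas~\ref{lem:anchor} and~\ref{lem:chain} give $p(f)\le\kappa$ and $p(g)\le\kappa$. The two budget vectors differ by less than $h$, while the prices must differ by at least $2G-\kappa$. This completes the proof.

\section{Discussion and Open Questions}

Theorem~\ref{thm:main} determines the constant approximability of Fisher markets with PLC utilities. The separable case is narrowed but not settled, and it leaves several questions.

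\begin{itemize}
\item Can a $1/3$-approximate equilibrium of an SPLC Fisher market be found in polynomial time? Theorem~\ref{thm:barrier} excludes unbounded amplification above $1/3$. It does not give an algorithm, and it does not exclude reductions of another kind.
\item Is $2/3$ the right bound for SPLC exchange markets?
\item Does Theorem~\ref{thm:main} hold for a narrower non-separable class, such as unit-demand utilities?
\item What is the best achievable guarantee if buyers may lose a large constant fraction of their optimal utility? Appendix~\ref{sec:weak} covers only a small, unspecified fraction.
\end{itemize}

\appendix
\section{Hardness with Approximately Optimal Bundles}\label{sec:weak}

An \emph{$(\eps,\delta)$-approximate equilibrium} is defined like an $\eps$-approximate one, except that each buyer only needs an affordable bundle with at least $1-\delta$ times its optimal utility. Deligkas et al.~\cite{DFHM26} proved hardness for $\eps<1/9$ and some $\delta>0$, with equal budgets, under the PCP-for-$\PPAD$ conjecture of~\cite{BPR16}. A proof of the conjecture has since been announced~\cite{Ope26}.

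We use the formulation from~\cite{DFHM26}: for some constant $\delta_0>0$, it is $\PPAD$-hard to satisfy all but a $\delta_0$ fraction of the gates of a \purec{} instance, even when each node is the input of exactly one gate. The standard gate sets simulate each other with constant overhead, so the same holds for our gates with out-degree at most two, with a smaller $\delta_0$.

\begin{theorem}\label{thm:weak}
Assume the PCP-for-$\PPAD$ conjecture. For every constant $\eps<1$ there is $\delta>0$ such that computing an $(\eps,\delta)$-approximate equilibrium of a PLC Fisher market is $\PPAD$-hard. For $\eps<1/3$, the same holds with capped-linear utilities. Both statements hold with equal budgets.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:weak}}

We use the Fisher markets of Sections~\ref{sec:main} and~\ref{sec:splc}. All constants below depend only on $\eps$. There are $O(n)$ buyers, each good is valued by $O(1)$ of them, and all utilities, budgets and supplies come from a fixed finite list.

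The \emph{core} of a gate is the set of goods created for its output nodes, including those of their anchors and amplifiers. Its \emph{crew} is the set of buyers who value a core good, and its \emph{scope} is the set of goods valued by the crew. The correctness proof of a gate uses only three facts:
\begin{itemize}
\item the bundles of its crew are optimal;
\item the crew's demand for each core good is between $\ell$ and $h$ times the supply;
\item the signal goods in its scope cost at most $P$.
\end{itemize}
Call a payment \emph{stray} if the buyer does not value the good it pays for.

\begin{lemma}\label{lem:robust}
There is $\delta_1>0$ such that, in every $(\eps,\delta_1)$-approximate equilibrium, the assignment~\eqref{eq:decode} satisfies each gate whose scope receives at most $\delta_1$ stray money.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of counterexamples with $\delta_1\to0$. There are finitely many types of gate, crew and scope, so we may assume that the type is fixed. Prices in the scope are bounded, because at least an $\ell$ fraction of each good is sold for a bounded amount of money. Bundles are bounded by $h$ times the supplies. Pass to a subsequence on which the decoded inputs are constant, and on which the prices in the scope and the crew's purchases of valued goods converge. In the limit, the signal goods in the scope cost at most $P$.

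The limit bundles are affordable. Any bundle that costs strictly less than the budget at the limit prices is eventually affordable, so it is no better than the limit bundle. Budgets are positive and utilities are continuous, so the limit bundles are optimal.

The upper bounds on demand pass to the limit. The crew's demand also meets the lower bound for every core good with a positive limit price, because stray purchases of that good vanish. Every core good other than a reference good has an insatiable buyer in the crew, so its limit price is positive. For a reference good $R$, the proof of Lemma~\ref{lem:amp} gives $p(R)>1$ from the bounds for $Y$ and the upper bound for $R$.

Hence the three facts hold in the limit. The conditions $p(g_u)\le1$ and $p(g_u)\ge G$ are closed, so inputs in $\{0,1\}$ keep their values there. By Lemmas~\ref{lem:transmit} to~\ref{lem:pur}, the limit satisfies the gate through output prices that are at most $\kappa<1$ or at least $2G>G$. These outputs decode in the same way far enough along the sequence, a contradiction.
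\end{proof}

\begin{lemma}\label{lem:stray}
For $0<\delta\le1/2$, the total stray money in an $(\eps,\delta)$-approximate equilibrium is $O(\sqrt\delta\,n)$.
\end{lemma}
\begin{proof}
The total budget is $O(n)$, so $O(\sqrt\delta\,n)$ goods have a price above $1/\sqrt\delta$. The buyers who value these goods have $O(\sqrt\delta\,n)$ money in total.

Consider any other buyer, and let $\omega$ be its stray spending. By moving this money to a good in which it is insatiable, it would gain $\Omega(\omega\sqrt\delta)$ utility. Its current utility is $O(1)$, so it can gain only $O(\delta)$. Thus $\omega=O(\sqrt\delta)$.
\end{proof}

Each good lies in $O(1)$ scopes. For $\delta\le\min(\delta_1,1/2)$, the two lemmas show that $O(\sqrt\delta\,n/\delta_1)$ gates are violated. There are at least $n/2$ gates, so this is at most a $\delta_0$ fraction once $\delta$ is a small enough constant.

Finally, the budgets are integer multiples of one constant $B_0>0$. Replace a buyer with budget $rB_0$ and utility $u(x)$ by $r$ buyers, each with budget $B_0$ and utility $u(rx)$. Each copy has the same optimal utility as the original buyer. By concavity, the sum of their $(1-\delta)$-optimal bundles is $(1-\delta)$-optimal for the original buyer. An $(\eps,\delta)$-approximate equilibrium of the new market therefore gives one of the old market, which proves Theorem~\ref{thm:weak}.

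\end{document}
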